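\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,times}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\U}{\mathcal U}
\newcommand{\rmax}{\widetilde{\max}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{abstract}
We show that partial regularity fails for the Homogeneous Complex Monge-Amp\`ere Equation (HCMA) with smooth strictly K\"ahler boundary data. First, we give boundary data over the unit disc, and geodesic segments in the space of K\"ahler metrics, for which the weak solution is nowhere $C^2$ on a non-empty open set. Such segments exist on an abelian surface and on every compact K\"ahler manifold of dimension at least five. Second, we prove that on a Riemann surface every segment is smooth on a dense open set, and that a self-tangency of the Hele-Shaw flow prevents the solution over the disc from being twice differentiable along a real hypersurface in the interior.
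\end{abstract}

\title[Dense singularities of the HCMA]{Dense singularities of the Homogeneous Complex Monge-Amp\`ere Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper asks how large the singular set of a solution to the Homogeneous Complex Monge-Amp\`ere Equation (HCMA) can be when the boundary data are smooth and strictly K\"ahler. Ross and Witt Nystr\"om \cite{RW} found solutions on $\PP^1\times\overline\D$ that are not twice differentiable on prescribed subsets of the boundary. We show, first, that in higher dimensions the singularities can be dense in an open subset of the interior, both over the disc and along geodesic segments. Second, we return to the setting of \cite{RW} and show that there the singularities fill a real hypersurface in the interior, but are never dense in an open set.

\subsection{Regularity of the HCMA over the disc}

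Let $(X,\omega)$ be a compact K\"ahler manifold. A \emph{K\"ahler potential} is a smooth function $\phi$ with $\omega+dd^c\phi>0$, where we normalise $dd^c\log|z|^2=\delta_0$. For a smooth family $(\phi_\tau)_{\tau\in\partial\D}$ of K\"ahler potentials, the weak solution to the HCMA is
\begin{equation}\label{eq:Phi}
\Phi:=\sup\{\psi:\ \psi\text{ is usc on }X\times\overline\D,\ \pi_X^*\omega+dd^c\psi\ge0,\ \psi(\cdot,\tau)\le\phi_\tau\text{ for }|\tau|=1\}.
\end{equation}
It is of class $C^{1,1}$ \cite{Chen,CTW}, hence twice differentiable almost everywhere, and one may hope that it is $C^2$ on a dense open set. We say a function is \emph{nowhere $C^2$} on an open set if it is not $C^2$ on any non-empty open subset. Throughout, $E=\C/\Z[i]$.

\begin{mainthm}\label{thm:A}
Let $(Y,\omega_Y)$ be any compact K\"ahler manifold of dimension at least five, or $E\times E$ with a suitable flat K\"ahler form. Give $X=\PP^1\times Y$ the form $\omega_{FS}+\omega_Y$. Then there is a K\"ahler potential $\phi$ on $X$ such that the weak solution with boundary data $\phi_\tau(z,y)=\phi(\tau z,y)$ is nowhere $C^2$ on a non-empty open subset of $X\times\D$.
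\end{mainthm}

A partial regularity theory over the disc was proposed by Chen-Tian \cite{ChenTian}. Ross and Witt Nystr\"om then showed that harmonic discs need not be dense \cite{RWDiscs}, and that $\pi_X^*\omega+dd^c\Phi$ can vanish on an open set \cite{RWRank}. On the open set exhibited in \cite{RWRank} the solution is smooth, and that paper ends with the ``somewhat bold'' conjecture that every solution is smooth away from the boundary of the set where the rank is not maximal. If that set is understood to be closed, the conjecture implies smoothness on a dense open set, which Theorem \ref{thm:A} rules out.

\subsection{Geodesic segments}

The weak geodesic joining K\"ahler potentials $\phi_0,\phi_1$ is the function $U(x,s)$ on $X\times(0,1)$ for which $U(x,\log|\tau|)$ solves the HCMA over the annulus with these boundary values. It too is $C^{1,1}$. By Darvas-Rubinstein \cite{DR},
\begin{equation}\label{eq:DR}
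U=\sup_{t\in\R}\{\psi_t+ts\},\qquad \psi_t:=\sup\{\psi\ \omega\text{-psh}:\psi\le\min(\phi_0,\phi_1-t)\},
\end{equation}
and each $\psi_t$ has bounded Laplacian, so is $C^1$.

\begin{mainthm}\label{thm:B}\
\begin{enumerate}
\item There is a flat K\"ahler form on $X=E\times E$ such that, for every $\epsilon>0$, some weak geodesic joining two K\"ahler potentials is nowhere $C^2$ on an open subset of $X\times(0,1)$ whose complement has measure less than $\epsilon$.
\item On every compact K\"ahler manifold $(X,\omega)$ of dimension at least five, some weak geodesic joining two K\"ahler potentials is nowhere $C^2$ on a non-empty open set.
\end{enumerate}
In both cases the envelope $\psi_0$ is also nowhere $C^2$ on a non-empty open set.
\end{mainthm}

Taking products gives examples in every dimension $n\ge2$. Lempert-Vivas \cite{LV}, Darvas-Lempert \cite{DL} and Darvas \cite{Darvas} showed that segments need not be regular up to the boundary, and Hu \cite{Hu} found an obstruction to higher regularity. The survey \cite{RWSurvey} records the existence of interior singularities as an open problem. More recently Xiao-Yao \cite{XY} and Guo-Sheng \cite{GS} constructed segments whose fibrewise form degenerates, in regions where the geodesic is smooth. We know of no earlier example in which the singular set has non-empty interior.

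The idea is as follows. For data with a local torus symmetry, a partial Legendre transform turns the HCMA into a family of obstacle problems in one complex variable, similar to the Hele-Shaw flow. When an island of the contact set disappears, the solution depends singularly on the parameters, and this is felt throughout the adjacent component of the non-contact set. Monodromy allows one component to surround infinitely many islands, which disappear at a dense set of parameters. This alone is not enough, since the Legendre transform of a function with corners can be smooth on a dense open set. We exclude corners by a Baire category argument.

\subsection{The case of a Riemann surface}

Let $\phi$ be a K\"ahler potential on $\PP^1$. For $t\in[0,1]$ let $\psi_t$ be the largest $\omega_{FS}$-subharmonic function below $\phi$ with Lelong number at least $t$ at $0$. The sets $\Omega_t=\{\psi_t<\phi\}$ form the Hele-Shaw flow. We say the flow has a \emph{tangency} at time $T\in(0,1)$ if $\Omega_T$ is the image of $\D$ under a smooth immersion of $\overline\D$ that is injective on $\D$ but not on $\partial\D$. Flows with tangency along any prescribed finite union $S\subset\PP^1\setminus\{0\}$ of points and disjoint smooth arcs are constructed in \cite{RW}. It is proved there that $\Phi$ is then not twice differentiable at the boundary points $(\tau^{-1}z,\tau)$, $z\in S$, $|\tau|=1$.

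\begin{mainthm}\label{thm:C}
Suppose the Hele-Shaw flow has a tangency at time $T$, and let $f\colon\D\to\Omega_T$ be a Riemann map with $f(0)=0$. Then the weak solution with boundary data $\phi(\tau z)$ is not twice differentiable at any point of the real hypersurface
$$\{(\tau^{-1}f(e^{i\theta}\tau),\tau):0<|\tau|<1,\ \theta\in\R\}\subset\PP^1\times\D.$$
\end{mainthm}

Our last result shows that dimension two is the lowest possible in Theorem \ref{thm:B}, and that the factor $Y$ cannot be dropped from Theorem \ref{thm:A}. Its main input is a generic regularity theorem for the obstacle problem \cite{FZ}.

\begin{mainthm}\label{thm:D}
On a compact Riemann surface, the weak geodesic joining any two K\"ahler potentials is smooth on a dense open set. So is the weak solution on $\PP^1\times\D$ with boundary data $\phi(\tau z)$, for any K\"ahler potential $\phi$.
\end{mainthm}

We do not know whether Theorem \ref{thm:B}(2) holds on every manifold of dimension two, three or four, nor whether Theorem \ref{thm:D} holds on $\PP^1\times\D$ for boundary data without symmetry.

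\section{The Legendre Transform}

\subsection{Two models}

Our examples are built on quotients
$$W=\big(\tilde C\times(\C/i\Z)^k\big)/\Gamma,$$
where $\tilde C$ is the universal cover of a Riemann surface $C$. We write $(w,\zeta)$ for a point upstairs and put $\xi=\Re\zeta$. The group $\Gamma$ acts on the variables $(w,\xi)\in\tilde C\times\R^k$ and on dual variables $(w,q)$, with quotients $M$ and $M^*$. Functions on $M$ are regarded as functions on $W$.

For a function $u(w,\xi)$ set
$$u^*(w,q):=\inf_\xi\{u(w,\xi)-q\cdot\xi\}.$$
This exchanges smooth superlinear functions with positive definite $\xi$-Hessian and smooth functions with negative definite $q$-Hessian and superlinear decay. The derivative $u^*_{w\bar w}$ is the Schur complement of the $\zeta$-block in the Levi form of $u$. So such a $u$ is strictly psh exactly when $u^*$ is strictly subharmonic in $w$. The K\"ahler form on $W$ will be $dd^c\rho$, where
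$$\rho=\beta(w)+\tfrac12|\xi|_w^2,\qquad \rho^*=\beta(w)-\tfrac12|q|_w^2$$
for a pair of dual Euclidean norms depending on $w$.

\emph{The torus model.} Let $k=1$ and $C=E$, and fix an irrational $\alpha\in\R$. Let $\Gamma$ be generated by the translations by $(1,\alpha)$, $(i,i\alpha)$ and $(0,1)$, acting on $(w,q)$ as it does on $(w,\xi)$. Take $\beta=|w|^2$ and the usual norm. The coordinates $(w,\zeta-\alpha w)$ identify $W$ with $E\times E$.

\emph{The Stein model.} Let $k=2$ and $\ell=\log|w^2-1|$. The plane domain $C_\epsilon=\{|\ell|<\epsilon\}$ retracts onto the figure eight $\{\ell=0\}$, so its fundamental group $\Gamma$ is free on the two lobes. Let the lobes act on $q$ by
\begin{equation}\label{eq:moves}
(q_1,q_2)\mapsto(q_1+q_2,q_2)\quad\text{and}\quad(q_1,q_2)\mapsto(q_1,q_2+q_1),
\end{equation}
and on $\zeta$ by the dual matrices. (Flat bundles of this kind appear in work of C\oe ur\'e-Loeb \cite{CL}.) Choose a smooth invariant family $R_w(q)$ of positive definite quadratic forms over $\overline{C_1}$. Let $\sigma$ be the logarithmic potential of a cut-off function equal to $1$ on $C_\epsilon$ and supported in $C_{2\epsilon}$. Then $\Delta\sigma=1$ on $C_\epsilon$, and $\|\sigma\|_{C^1(C_1)}\to0$ as $\epsilon\to0$. So if $\Lambda$ is large and then $\epsilon$ is small,
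$$|q|_w^2:=(1-\Lambda\sigma)R_w(q)$$
is positive and superharmonic in $w$ over $C:=C_\epsilon$, for each fixed $q\neq0$. Let $\beta$ be a smooth strictly subharmonic exhaustion of $C$. Then $\rho$ is a strictly psh exhaustion of $W$, so $W$ is a Stein threefold.

In both models $|q|^2_w$ is superharmonic in $w$, and for $\gamma\in\Gamma$ the function $\rho^*\circ\gamma-\rho^*$ is affine in $q$ and harmonic in $w$.

\subsection{Envelopes}

By a \emph{pair} we mean two smooth functions $\phi_0,\phi_1$ on $M$, constant outside a compact set, such that $u_j:=\rho+\phi_j$ is strictly psh. We define $\psi_t$ and $U$ on $W$ by \eqref{eq:DR}. Put
$$F_j:=u_j^*,\qquad a=(q,t),\qquad G(w,a):=\min(F_0(w,q),F_1(w,q)-t).$$
Let $\Psi(\cdot,a)$ be the largest subharmonic minorant of $G(\cdot,a)$ on $\tilde C$, and let
$$\Omega_a:=\{w\in\tilde C:\Psi(w,a)<G(w,a)\}.$$
By standard potential theory $\Psi$ is continuous, and is harmonic in $w$ on $\Omega_a$. It is concave in $a$ because $G$ is, and $\Psi-\rho^*$ is $\Gamma$-invariant. We have $\Psi=F_0$ for $t\ll0$ and $\Psi=F_1-t$ for $t\gg0$.

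\begin{lemma}\label{lem:legendre}
$\rho+\psi_t=\sup_q\{\Psi(w,q,t)+q\cdot\xi\}$.
\end{lemma}
\begin{proof}
The right hand side is continuous and psh, lies below $u_0$ and $u_1-t$, and differs from $\rho$ by a function on $M$. Conversely, let $\psi$ be a candidate for $\psi_t$. Replacing it by its supremum over the tori on which $(w,\xi)$ is constant, we may assume $\rho+\psi$ is a function of $(w,\xi)$, convex in $\xi$. By Kiselman's minimum principle \cite{Kiselman}, $(\rho+\psi)^*$ is subharmonic in $w$ or $-\infty$. So it is at most $\Psi$, and we transform back.
\end{proof}

We can therefore treat $U$ and $\psi_0$ together, by writing
\begin{equation}\label{eq:calU}
\U(w,b):=\sup_a\{\Psi(w,a)+a\cdot b\}.
\end{equation}
This has two readings. Either $a=(q,t)$, $b=(\xi,s)$ and $\U=\rho+U$, or $t=0$ is frozen, $a=q$, $b=\xi$ and $\U=\rho+\psi_0$. The supremum is attained (for $0<s<1$), and each maximiser is a subgradient of $\U(w,\cdot)$.

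\begin{definition}
A point $(w,a)$ is \emph{sharp} if, for some $e\in\R^k$, the second difference
\begin{equation}\label{eq:Theta}
\Theta_\delta(w):=2\Psi(w,q,t)-\Psi(w,q+\delta e,t)-\Psi(w,q-\delta e,t)
\end{equation}
satisfies $\Theta_\delta(w)/\delta^2\to\infty$ as $\delta\to0$. This notion is $\Gamma$-invariant.
\end{definition}

\section{Generic Potentials}

Fix a relatively compact open set $M_1\subset M$, taking $M_1=M$ in the torus model. Let $\mathcal B$ be the Banach space of continuous $f=(f_0,f_1)$ that vanish outside $M_1$. Its dual consists of the finite signed measures on $M_1\times\{0,1\}$. Let $\Psi^f$ and $\U^f$ be given by the above formulae with $\phi_j+f_j$ in place of $\phi_j$. Each $F_j$ is an infimum of functions affine in $(f,q)$. Hence $\Psi^f(w,a)$ is jointly concave in $(f,a)$, and $\U^f(w,b)$ is concave in $f$. Both are $1$-Lipschitz in $f$.

Fix a countable dense set of points $(w,b)$ for each reading of \eqref{eq:calU}, and call these \emph{test points}. A pair is \emph{generic} if at every test point $f\mapsto\U^f(w,b)$ has a unique supergradient at $f=0$.

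\begin{lemma}\label{lem:mazur}
Every pair is a $C^\infty$-limit of generic pairs that agree with it outside $M_1$.
\end{lemma}
\begin{proof}
This is Mazur's argument \cite{Mazur}. Fix a test point and a smooth $f\in\mathcal B$. The number $\inf_{\epsilon>0}(2\U-\U^{\epsilon f}-\U^{-\epsilon f})/\epsilon\ge0$ is upper semicontinuous in the pair. It vanishes at all but countably many points of each line in the direction $f$, so its zero set is a dense $G_\delta$. Intersect these sets over the test points and a countable dense set of $f$.
\end{proof}

Given $a=(q,t)$, let $\iota_j(w)\in M$ be the class of $(w,\xi)$, where $\xi$ minimises $u_j(w,\xi)-q\cdot\xi$. The maps $\iota_j$ are locally injective and have countable fibres. We call $a$ \emph{confined} if $\overline{\Omega}_a\times\{q\}$ lies over a compact subset of $M^*$ and both $\iota_j$ map $\overline\Omega_a$ into $M_1$. In the torus model this is automatic.

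If $a$ is confined then Brownian motion started at $w\in\Omega_a$ almost surely reaches $\partial\Omega_a$. In the Stein model this is because $\Omega_a$ lies over a compact subset of $C$. In the torus model it is because $\C\setminus\Omega_a$ is not polar, as $\Psi=|w|^2+O(1)$ cannot be harmonic on $\C$. So harmonic measure $\nu_w$ is a probability measure on $\partial\Omega_a$ with no atoms, and
\begin{equation}\label{eq:hm}
g(w)\le\int g\,d\nu_w
\end{equation}
whenever $g$ is usc and bounded above on $\overline\Omega_a$ and subharmonic on $\Omega_a$.

\begin{proposition}\label{prop:nocorner}
Suppose the pair is generic, $a$ is confined and $w_0\in\Omega_a$. Let $\mathcal F$ be the convex set of all $b$ for which $a$ attains the supremum defining $\U(w_0,b)$. If $(w_0,b_0)$ is a test point and $b_0$ lies in the relative interior of $\mathcal F$, then $\mathcal F=\{b_0\}$.
\end{proposition}

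\begin{proof}
Since $-\mathcal F$ is the superdifferential of $\Psi(w_0,\cdot)$ at $a$, we must show that this function is differentiable at $a$. Write $\Omega=\Omega_a$ and $\nu=\nu_{w_0}$. For $z\in\tilde C$ let $\mathcal M_z\subset\mathcal B^*$ be the superdifferential of $f\mapsto\Psi^f(z,a)$ at $0$. Its elements have norm at most one.

\emph{Step 1: $\mathcal M_{w_0}$ is finite dimensional.} Let $\mathcal S$ be the convex set of $(\mu,b)$ such that
$$\Psi^f(w_0,a')\le\Psi(w_0,a)+\mu(f)-b\cdot(a'-a)\quad\text{for all }f,a'.$$
Equivalently, $b\in\mathcal F$ and $\mu$ is a supergradient of $f\mapsto\U^f(w_0,b)$ at $0$. So $\mathcal S$ projects onto $\mathcal F$, with a single point over $b_0$. Every $b\in\mathcal F$ occurs with positive weight in a convex combination of points of $\mathcal F$ equal to $b_0$, so there is a single point over every $b$. Hence $\mathcal S$ is finite dimensional. By the Hahn-Banach theorem $\mathcal M_{w_0}$ is its other projection.

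\emph{Step 2: for $\nu$-almost every $z$, the set $\mathcal M_z$ is a single Dirac mass.} Let $\mathcal V$ be the span of $\mathcal M_{w_0}-\mathcal M_{w_0}$, and put
$$\lambda^f(z):=\lim_{\epsilon\downarrow0}\frac{2\Psi-\Psi^{\epsilon f}-\Psi^{-\epsilon f}}{\epsilon}(z,a)=\max_{\mu,\mu'\in\mathcal M_z}(\mu-\mu')(f)\ge0.$$
The quotients are bounded, continuous and superharmonic on $\Omega$, so $\lambda^f(w_0)\ge\int\lambda^f d\nu$. Apply this to a countable dense subset of the annihilator of $\mathcal V$. We get $\mathcal M_z-\mathcal M_z\subset\mathcal V$ for $\nu$-almost every $z$.

As $\mathcal V$ is finite dimensional, its elements have only countably many atoms between them. As $\nu$ has no atoms, we may also assume that neither $(\iota_0z,0)$ nor $(\iota_1z,1)$ is among these. Now $\Psi(z,a)=F_j(z,q)-jt$ for some $j$. Then $\Psi^f(z,a)\le\Psi(z,a)+f_j(\iota_jz)$, so the Dirac mass at $(\iota_jz,j)$ belongs to $\mathcal M_z$. Any other element of $\mathcal M_z$ has the same atom and norm at most one, so is equal to it. In particular $j$ is unique, and $G$ is smooth near $(z,a)$.

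\emph{Step 3: for such $z$, the function $\Psi(z,\cdot)$ is differentiable at $a$.} Choose $f\in\mathcal B$ that vanishes at $(\iota_jz,j)$ and is negative on the rest of $M_1\times\{0,1\}$. Let
$$\sigma:=\lim_{\epsilon\downarrow0}\epsilon^{-1}(\Psi-\Psi^{\epsilon f})(\cdot,a)\ge0.$$
By Step 2, $\sigma(z)=0$. At any point $z'$ where $\Psi=F_l-lt$ we have $\sigma(z')\ge-f_l(\iota_lz')$. So $\sigma>0$ on $\partial\Omega$ outside a countable set, and then $\sigma>0$ on $\Omega$ by \eqref{eq:hm}. It follows that $\sigma>0$ on $\partial D$ for every small disc $D$ centred at $z$.

Fix a direction $e$ in the space of parameters $a$. Let $\mu_\delta$ be the harmonic measure at $z$ of $D\cap\Omega_{a+\delta e}$, or the Dirac mass at $z$ if $z\notin\Omega_{a+\delta e}$. Then $\Psi(z,a+\delta e)=\int\Psi(\cdot,a+\delta e)\,d\mu_\delta$. Any weak limit $\mu$ as $\delta\downarrow0$ therefore satisfies
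$$\Psi(z,a)=\int\Psi(\cdot,a)\,d\mu,\qquad \Psi^{\epsilon f}(z,a)\le\int\Psi^{\epsilon f}(\cdot,a)\,d\mu.$$
Thus $0=\sigma(z)\ge\int\sigma\,d\mu$, so $\mu(\partial D)=0$. This proves $\mu_\delta(\partial D)\to0$.

Given $\eta>0$, take $D$ and $\delta>0$ small. At points of the support of $\mu_\delta$ in the interior of $D$,
$$\Psi(\cdot,a+\delta e)=G(\cdot,a+\delta e)\ge\Psi(\cdot,a)+\delta(\partial_eG(z,a)-\eta),$$
while on $\partial D$ we have $\Psi(\cdot,a+\delta e)\ge\Psi(\cdot,a)-O(\delta)$. Integrating, and using that $\Psi(\cdot,a)$ is subharmonic,
$$\Psi(z,a+\delta e)\ge\Psi(z,a)+\delta(\partial_eG(z,a)-\eta)-o(\delta).$$
As $e$ and $\eta$ are arbitrary and $\Psi(z,\cdot)$ is concave, it is differentiable at $a$.

\emph{Step 4.} For a direction $e$, with $q$-component $e'$, let
$$\lambda(w):=\lim_{\delta\downarrow0}\delta^{-1}\big(2\Psi(w,a)-\Psi(w,a+\delta e)-\Psi(w,a-\delta e)\big).$$
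This is a decreasing limit, so $\lambda$ is usc. It is harmonic on $\Omega$, because the quotients are harmonic near any given point of $\Omega$ for small $\delta$. By Step 3 it vanishes $\nu$-almost everywhere. Since $a$ is confined, we can use $\Gamma$ to move any point of $\overline\Omega\times\{q\}$ into a fixed compact set, where $\Psi$ is Lipschitz in $a$. This gives $\lambda(w)\le O(1+|e'|_w)$ on $\overline\Omega$. So \eqref{eq:hm} applies to $\lambda-\eta|e'|_w^2$ for each $\eta>0$, and yields $\lambda(w_0)\le\eta|e'|^2_{w_0}$. Hence $\lambda(w_0)=0$ for all $e$, as required.
\end{proof}

\begin{corollary}\label{cor:criterion}
Suppose the pair is generic. Let $N$ be a set of points $(w,a)$, $a=(q,t)$, such that $a$ is confined, $w\in\Omega_a$, and $(w,q',t)$ is sharp for some $q'$ arbitrarily close to $q$. Then, in either reading of \eqref{eq:calU}, there is no non-empty open set on which $\U$ is $C^2$ and $(w,\nabla_b\U)\in N$.
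\end{corollary}
\begin{proof}
Suppose there is one, and shrink it so that the $b$-Hessian of $\U$ has constant rank. Take a test point $(w_0,b_0)$ in it and let $a=\nabla_b\U(w_0,b_0)$. If the rank is full, the inverse function theorem shows that $\Psi(w_0,\cdot)$ is $C^2$ near $a$. This contradicts the presence of sharp points. Otherwise the convex set $\mathcal F$ agrees near $b_0$ with $\{b:\nabla_b\U(w_0,b)=a\}$, which is a $C^1$ submanifold of positive dimension. Then $b_0$ is in the relative interior of $\mathcal F$, contradicting Proposition \ref{prop:nocorner}.
\end{proof}

\section{Designer Potentials}\label{sec:designer}

We now create sharp points by digging thin wells in the obstacle. Fix a pair, and finitely many small closed coordinate discs $D_i\subset\tilde C$, with centres $z_i$, that project injectively onto disjoint discs in $C$. Fix a smooth function $A\ge0$ of $q$, which is $1$-periodic in the torus model and compactly supported in the Stein model. We assume that over each $D_i$
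\begin{equation}\label{eq:concave}
F_0-\theta A\text{ has negative definite $q$-Hessian for all }\theta\in[0,1].
\end{equation}
Take cut-off functions $\vartheta_i$ supported inside $D_i$ and equal to $1$ near $z_i$, and set
$$\chi_m(w):=\frac1m\sum_i\vartheta_i(w)\log(|w-z_i|^2+e^{-m}).$$
Then $-1\le\chi_m\le0$, $\chi_m(z_i)=-1$ and $\Delta\chi_m\ge-O(1/m)$. Also $\chi_m\to0$ locally uniformly away from the $z_i$. We extend $A\chi_m$ to a function on $M^*$. For large $m$, the functions $F_0+A\chi_m$ and $F_1$ are the transforms of a pair. Let $\phi^m$ be any pair whose transforms differ from these by at most $1/m$ in $C^2(M^*)$, and mark the associated objects with a superscript $m$.

\begin{lemma}\label{lem:thin}
Uniformly in $(w,a)$ we have $\Psi+A\chi_m-O(1/m)\le\Psi^m\le\Psi+O(1/m)$.
\end{lemma}
\begin{proof}
The upper bound is clear. For the lower bound let $\Psi_-=F_0-\sup|F_1-F_0|-\max(t,0)$. This lies below $G$ and within a bounded distance of it. If $\epsilon$ is a large multiple of $1/m$, then $(1-\epsilon)\Psi+\epsilon\Psi_-+A\chi_m-1/m$ is subharmonic and lies below $G^m$.
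\end{proof}

In particular, a compact set of points $(w,a)$ with $w\in\Omega_a$, which avoids the translates of the centres $z_i$, satisfies $w\in\Omega_a^m$ for all large $m$.

\begin{proposition}\label{prop:well}
Let $D$ be one of the discs $D_i$, with centre $z$. Let $I$ be a compact interval, $e\in\R^k$ and $r_1<r_2$. Suppose that for all $t\in I$ and $r\in[r_1,r_2]$:
\begin{enumerate}
\item $D\subset\Omega_{(re,t)}$;
\item the gap $v(r):=F_0(z,re)-\Psi(z,re,t)$ satisfies $A(r_1e)<v(r_1)$ and $A(r_2e)>v(r_2)$;
\item for each $w\in\partial D$, both one-sided $r$-derivatives of $\Psi(w,re,t)$ are larger than the $r$-derivative of $F_0(z,re)-A(re)$.
\end{enumerate}
Then for all large $m$ and all $t\in I$ there is an $r\in[r_1,r_2]$ such that $(w,re,t)$ is sharp for $\phi^m$, for every $w$ in the component of $\Omega^m_{(re,t)}$ containing $\partial D$.
\end{proposition}

\begin{proof}
By compactness it is enough to consider times $t_m\to t$. Write $\Psi_r^m$, $G_r^m$, $F_r^m$ for $\Psi^m$, $G^m$, $F_0^m$ at the parameter $(re,t_m)$. Let $H_r^m$ be the harmonic function on $D$ with boundary values $\Psi^m_r$. By (1) and Lemma \ref{lem:thin}, $H_r^m\to\Psi(\cdot,re,t)$ uniformly. So by (1) and (2), for large $m$ the number $\max_D(H_r^m-G_r^m)$ is negative at $r_1$ and positive at $r_2$. It therefore vanishes at some $r=r_m$.

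For this $r$, replacing $\Psi_r^m$ by $H_r^m$ on $D$ gives a candidate for the envelope. So $\Psi_r^m$ is harmonic inside $D$, and it touches $G^m_r$ at some point $x_m\in D$. By (1), $x_m\to z$ and the contact is with $F_r^m$. The equality at $x_m$ and the inequality $H^m_r\le F^m_r$ at $z$ give
$$-A(r_me)\chi_m(x_m)=v(r_m)+o(1),\qquad A(r_me)\le v(r_m)+o(1).$$
As $v$ is bounded away from zero, $\chi_m(x_m)\to-1$. Limits of supergradients of concave functions are supergradients of the limit. So by (3), for large $m$ there is a number $p$ such that, at $r=r_m$,
$$\partial_rF_r^m(x_m)<p\qquad\text{and}\qquad\Psi^m_{r-\delta}\le\Psi_r^m-p\delta\ \text{ on }\partial D\text{ for }\delta>0.$$
By the maximum principle the second inequality holds on $D$. By concavity $\Psi^m_{r+\delta}\le F_r^m+\delta\,\partial_rF_r^m$. Hence near $x_m$ the second difference \eqref{eq:Theta} for $\phi^m$ satisfies
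$$\Theta_\delta\ge\delta(p-\partial_rF^m_r)-(F_r^m-\Psi_r^m)\ge c\delta-O(|w-x_m|^2)$$
with $c>0$. Here $m$ is fixed, and we used that $F_r^m-\Psi_r^m$ is smooth and non-negative and vanishes at $x_m$. Thus $\Theta_\delta\ge c\delta/2$ on a disc about $x_m$ of radius comparable to $\sqrt\delta$.

Let $\mathcal O$ be the union of $D$ and the component in the statement. Since $\Psi_r^m$ is harmonic on $\mathcal O$, the function $\Theta_\delta\ge0$ is superharmonic there. Compare it with the Green's function, with pole at $x_m$, of a relatively compact subdomain containing a given $w\in\mathcal O$. This gives $\Theta_\delta(w)\ge c(w)\,\delta/\log(1/\delta)$ with $c(w)>0$.
\end{proof}

\section{Singularities of Geodesic Segments}

\subsection{The abelian surface}

\begin{proof}[Proof of Theorem \ref{thm:B}(1)]
In the torus model put $y=\Im w$, and start with the pair $\phi_0=0$, $\phi_1=\frac1{100}\cos2\pi y$. The functions $g_j(y)=2y^2+\phi_j$ are strictly convex, and
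$$\Psi=\Re w^2-\tfrac12q^2+\Pi(y,t),$$
where $\Pi(\cdot,t)$ is the convex envelope of $\min(g_0,g_1-t)$. So $w\in\Omega_{(q,t)}$ if and only if $(y,t)$ lies in a certain open set $N_0$. This set contains $(\frac14,0)$, and on it $|t|\le\frac1{100}$ and $0<F_0-\Psi\le\frac1{50}$.

Given $y$ and $0<s<1$, write $y=(1-s)y_0+sy_1$ with $g_0'(y_0)=g_1'(y_1)$. There is a unique $t=t(y,s)$ for which $g_0$ and $g_1-t$ have a common tangent line at $y_0$ and $y_1$, and this $t$ maximises $\Pi(y,t)+ts$. If $\sin2\pi y\ne0$ then $y$ lies strictly between $y_0$ and $y_1$, so $(y,t(y,s))\in N_0$. Hence we can choose finitely many open rectangles $Y_i\times I_i$, with $Y_i\subset(0,1)$ and closures in $N_0$, whose union contains $(y,t(y,s))$ for all $(y,s)\in(0,1)^2$ outside a set of arbitrarily small measure. We arrange that $0\in I_1$.

For each $i$ choose a disc $D_i$ in the strip $\{y\in Y_i\}$. We take these to have disjoint images in $E$ and small total area, and to avoid the edges of all the strips. Let $A=\frac1{50}(1-\cos2\pi q)$, so \eqref{eq:concave} holds. By Lemma \ref{lem:mazur} we can take the pairs $\phi^m$ of Section \ref{sec:designer} to be generic.

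Proposition \ref{prop:well} applies to $D_i$ and $\overline{I_i}$ with $e=1$, with $r_1>0$ small and $r_2=\frac25$. Indeed $A(r_2)>\frac1{50}$, and (3) holds because $\partial_q\Psi=\partial_qF_0$ and $A'>0$ on $[r_1,r_2]$. Let $S_i$ be the strip $\{y\in Y_i\}$ with all the translates of all the discs removed. It is connected, and for large $m$ its closure lies in $\Omega^m_{(q,t)}$ for all $q$ and all $t\in I_i$. So for each $t\in I_i$ there is a $q_*$ such that $(w,q_*,t)$ is sharp for all $w\in S_i$. Since $S_i$ is invariant under $w\mapsto w+1$, the same holds with $q_*$ replaced by any element of
$$q_*+\Z\alpha+\Z,$$
and this set is dense. Thus Corollary \ref{cor:criterion} applies to $\phi^m$, with $N$ the union of the translates of the sets $S_i\times\R\times I_i$.

It follows that $\psi^m_0$ is nowhere $C^2$ over $S_1$. It also follows that $U^m$ is nowhere $C^2$ on the set $\{(w,\nabla_b\U^m)\in N\}$, which is open as $U^m$ is $C^1$. For $w$ not a translate of a centre, Lemma \ref{lem:thin} shows that $\U^m(w,\cdot)\to\U(w,\cdot)$. These functions are convex and $C^1$, so their gradients converge. By Fatou's lemma the measure of our open set has lower limit at least that of $\{(w,\nabla_b\U)\in N\}$, which is as close as we like to full measure.
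\end{proof}

\subsection{The Stein model}

Let $Q=\{q\in\R^2:|q_1|,|q_2|<1\}$.

\begin{lemma}\label{lem:euclid}
Suppose $\mathcal Q\subset Q$ contains a vector of irrational slope, and is closed under the maps \eqref{eq:moves} and their inverses whenever the image lies in $Q$. Then $\mathcal Q$ is dense in $Q$.
\end{lemma}
\begin{proof}
The subtractive Euclidean algorithm stays in $Q$, and produces arbitrarily small $q\in\mathcal Q$ with $q_2\ne0$. Repeatedly adding $\pm q_2$ to $q_1$ shows that $\overline{\mathcal Q}$ contains $(x,0)$ whenever $|x|<1$. The set $\overline{\mathcal Q}\cap Q$ is closed under the same moves. Every vector in $Q$ of rational slope can be moved within $Q$ to some $(x,0)$, again by the Euclidean algorithm, and these vectors are dense.
\end{proof}

We write $\rmax$ for a regularised maximum. It is smooth, dominates the maximum, agrees with it when the arguments differ by at least $1$, and preserves strict plurisubharmonicity.

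\begin{proposition}\label{prop:stein}
In the Stein model there are a generic pair and an open set $N$, meeting $\{t=0\}$, that satisfy the hypotheses of Corollary \ref{cor:criterion}. Moreover, outside a compact subset of $W$ we have $\phi_0=0$, $\phi_1=1$, and $\psi_t=0$ for $|t|\le\frac12$.
\end{proposition}

\begin{proof}
For constants $\Lambda,c$ we start with the pair given by
$$u_0=\rmax(\tfrac12\rho+c,\ \rho),\qquad u_1=\rmax(\tfrac12\rho+c+\Lambda\ell,\ \rho+1).$$
Then $F_j\ge\rho^*+j$, with equality outside a compact subset of $M^*$. Let $w_*\in\tilde C$ lie over the node of the figure eight. Let $\mathcal G$ be the union of the four lifts, starting at $w_*$, of the two lobes traversed in either direction.

On a fixed compact neighbourhood of $\mathcal G\times\overline Q$ we have $F_0=(\frac12\rho)^*+c$ and $F_1=F_0+\Lambda\ell$, once $c$ is large compared with $\Lambda$. On circles of a fixed small radius centred on $\mathcal G$, the harmonic function $\ell$ has mean zero, so $\min(0,\ell)$ has uniformly negative mean. Take $\Lambda$ large. Then for $q\in\overline Q$ the mean of $G(\cdot,q,0)$ over each such circle is less than its value at the centre, so $\mathcal G\subset\Omega_{(q,0)}$. By continuity there are $t_0\in(0,\frac12)$ and a small closed disc $D_0$ about $w_*$ with
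\begin{equation}\label{eq:percolate}
\mathcal G\cup D_0\subset\Omega_{(q,t)}\quad\text{for }q\in\overline Q,\ |t|\le t_0.
\end{equation}

We dig one well, in a disc $D_1$ inside $D_0$ on which $\ell\ne0$. Choose $e\in\partial Q$ of irrational slope and a linear form $l$ with $l(e)=1$. Take $r_1=\frac13$, $r_2=\frac23$ and $I=[-t_0,t_0]$. Let $g\ge0$ be a smooth convex function of linear growth, which is very small at $r_1$ and very steep on $[r_1,r_2]$. Then $g\circ l$ satisfies conditions (2) and (3) of Proposition \ref{prop:well}. Let $A(q)=\vartheta(q/R)\,g(l(q))$, where $\vartheta$ is a cut-off function equal to $1$ near $0$. The Hessian of $A$ is at least $-O(1/R)$, so \eqref{eq:concave} holds for large $R$.

Let $B=F_0-\rho^*\ge0$, with compact support $\mathcal K\subset M^*$. For large $m$ the function $F_0^m-B$ is subharmonic in $w$, since on $\mathcal K$ it is $C^2$-close to $\rho^*+A\chi_m$. It lies below $F_0^m$, and below $F^m_1-t$ when $|t|\le\frac12$. So for these $t$ we have $\Psi^m=F_0^m$ outside $\mathcal K$. By Lemma \ref{lem:legendre}, $\psi^m_t=\phi_0^m$ outside a compact set.

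For each $m$, choose $M_1$ to contain the images of $\mathcal K$ under the maps $\iota_j$ belonging to $(F_0+A\chi_m,F_1)$. Use Lemma \ref{lem:mazur} to choose $\phi^m$ generic, and so close to this pair that its own maps $\iota_j$ send $\mathcal K$ into $M_1$. Then every $a$ with $|t|\le\frac12$ is confined.

Fix a large $m$. Then \eqref{eq:percolate} holds for $\phi^m$ once the interior of $D_1$ is removed. For $|t|\le t_0$, let $\mathcal Q$ be the set of $q\in Q$ such that $(w,q,t)$ is sharp for all $w$ in the component of $\Omega^m_{(q,t)}$ containing $w_*$. By Proposition \ref{prop:well}, $\mathcal Q$ contains a non-zero multiple of $e$. The component contains the endpoints of the four arcs of $\mathcal G$, so by $\Gamma$-invariance $\mathcal Q$ satisfies the hypothesis of Lemma \ref{lem:euclid}. We may thus take $N=(D_0^\circ\setminus D_1)\times Q\times(-t_0,t_0)$.
\end{proof}

\subsection{Arbitrary manifolds}

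It remains to place the Stein model inside $X$. The gluing by regularised maxima is standard; compare \cite{XY}.

\begin{proof}[Proof of Theorem \ref{thm:B}(2)]
Take the pair from Proposition \ref{prop:stein}. Choose $(w_0,a_0)\in N$ with $a_0=(q_0,0)$, and a supergradient $-b_0=-(\xi_0,s_0)$ of $\Psi(w_0,\cdot)$ at $a_0$. Since $w_0\in\Omega_{a_0}$, the formulae for $\Psi$ at large $|t|$ force $0<s_0<1$. Let $x_0\in W$ lie over $(w_0,\xi_0)$.

A Stein manifold of dimension $d>1$ embeds properly in $\C^{\lfloor3d/2\rfloor+1}$ \cite{EG,Schurmann}. So $W$ is a closed submanifold of $\C^n$, where $n=\dim X\ge5$. The tangent bundle of $W$ is an extension of bundles pulled back from $C$, so is topologically trivial. The normal bundle therefore has $c_1=0$. It is topologically trivial because $W$ has the homotopy type of a $3$-complex, and so holomorphically trivial by Grauert's theorem. By the Docquier-Grauert theorem a neighbourhood of $W$ is then biholomorphic to a neighbourhood of $W\times\{0\}$ in $W\times\C^{n-3}$ (see \cite{Forstneric} for both theorems). Let $z'$ be the coordinate on $\C^{n-3}$.

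Choose $R$ so that $\{\rho<R-1\}$ contains $x_0$ and the compact set of Proposition \ref{prop:stein}. Let $L=\{\rho\le R\}$, and let $V=\{\rho<R+1\}\times\{|z'|<r\}$ with $r$ small. The set $L$ is holomorphically convex in $W$, hence polynomially convex in $\C^n$. So there is a smooth strictly psh function $\chi$ on $\C^n$ that is very negative on $L$ and very large on $\partial V$. Then
$$\hat u_j:=\rmax(u_j+|z'|^2,\ \chi+j)$$
equals $u_j+|z'|^2$ near $L$, and equals $\chi+j$ near $\partial V$.

Take a coordinate ball in $X$ on which $\omega$ has a potential $\varphi$ with a strict minimum at the centre. After a dilation we regard $\overline V$ as a subset of the ball very close to the centre. Take a suitably scaled regularised maximum of $\varphi$ and $\text{const}+\epsilon\chi$, and subtract $\varphi$. For all small $\epsilon>0$ this gives a K\"ahler potential $\phi_*$ on $X$ with $\omega+dd^c\phi_*=\epsilon\,dd^c\chi$ on $V$. Define K\"ahler potentials
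\begin{equation}\label{eq:phiX}
\phi_j^X:=\phi_*+\epsilon(\hat u_j-\chi),
\end{equation}
where $\hat u_j-\chi$ is extended by the constant $j$. Let $\psi^X_t$ and $U^X$ be their envelopes and geodesic, and on $V$ put
$$\hat\psi_t:=\epsilon^{-1}(\psi^X_{\epsilon t}-\phi_*)+\chi-|z'|^2.$$

We claim that $\hat\psi_t=\rho+\psi_t$ when $|t|\le\frac12$, $\rho<R$ and $z'$ is small. The function $\phi_*+\epsilon\max(\rho+\psi_t+|z'|^2-\chi,0)$ on $V$, extended by $\phi_*$, is a candidate for $\psi^X_{\epsilon t}$. This gives one inequality. Conversely, for fixed small $z'$ the function $\hat\psi_t$ is psh on $\{\rho<R\}$ and lies below $u_0$ and $u_1-t$. As $\rho+\psi_t=u_0$ on $\{\rho>R-1\}$, the function $\max(\hat\psi_t-\rho,\psi_t)$ extends to a candidate for $\psi_t$ on $W$. This gives the other.

The function $\hat U=\sup_t\{\hat\psi_t+ts\}$ differs from $\epsilon^{-1}U^X$ by a smooth function, so is $C^1$. By the claim and concavity in $t$, the supremum at $(x_0,0,s_0)$ is attained at $t=0$. At nearby points it is attained at $t=\partial_s\hat U\in(-\frac12,\frac12)$. So near this point $\hat U=\rho+U$, again by concavity. In particular $\rho+U$ is $C^1$ there, and its $b$-gradient at $(w_0,b_0)$ is $a_0$. As $N$ is open, Corollary \ref{cor:criterion}, applied on each slice $z'=\text{const}$, shows that $U^X$ is nowhere $C^2$ near this point. In the same way $\hat\psi_0=\rho+\psi_0$ is $C^1$, with $\xi$-gradient $q_0$ at $x_0$, so $\psi_0^X$ is nowhere $C^2$ near $x_0$.
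\end{proof}

\section{Dirichlet Problem over the Disc}

We now show that the envelope $\psi_0$ on $Y$ appears as part of a solution over the disc, using the degenerate solution of \cite{RWRank} in the $\PP^1$ direction.

\begin{proof}[Proof of Theorem \ref{thm:A}]
For each small $\epsilon$ we have K\"ahler potentials $\phi_0,\phi_1$ on $Y$ whose envelope $\psi_0$ is nowhere $C^2$ on a non-empty open set $\mathcal W$, with two further properties. First, $\|\phi_1-\phi_0\|_{C^1}=O(\epsilon)$. Second, wherever $d(\phi_1-\phi_0)\ne0$ the forms $\omega_Y+dd^c\phi_j$ are at least $\epsilon$ times a fixed K\"ahler form. In dimension at least five these are the potentials \eqref{eq:phiX}. On $E\times E$ we multiply the form and potentials of Theorem \ref{thm:B}(1) by $\epsilon$.

Put $u=1/z$. By \cite[Section 2]{RWRank} there is a K\"ahler potential $\phi'$ on $\PP^1$ with $\phi'\ge-\log(1+|u|^2)$, and with equality for $u\in[-1,1]$. Let $\lambda\colon\PP^1\to[0,1]$ be smooth, equal to $0$ for $u\in[-1,-\frac12]$ and to $1$ for $u\in[\frac12,1]$. Set
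$$\phi(z,y):=\phi'(z)+(1-\lambda(z))\phi_0(y)+\lambda(z)\phi_1(y).$$
The $\PP^1$-block of $\omega+dd^c\phi$ is bounded below independently of small $\epsilon$. The mixed terms are $O(\epsilon)$, and where they are non-zero the $Y$-block is at least a multiple of $\epsilon$. So $\phi$ is a K\"ahler potential when $\epsilon$ is small.

The function $\psi_0(y)-\log(1+|u|^2)$ is a candidate for \eqref{eq:Phi}. So $v:=\Phi+\log(1+|u|^2)$ satisfies $v\ge\psi_0$. For fixed $y$ it is psh in $(u,\tau)\in\C\times\D$. Let $c_0=-\frac34$ and $c_1=\frac34$, and consider the holomorphic discs
$$u=c_j\tau+\kappa+\bar\kappa\tau^2,\qquad\kappa\in\C,\ |\kappa|<\tfrac18.$$
On $|\tau|=1$ the number $u/\tau=c_j+2\Re(\bar\kappa\tau)$ is real and within $\frac14$ of $c_j$, so $v=\phi_j(y)$ there. Hence $v\le\phi_j(y)$ on these discs.

For each $j$ the discs cover a neighbourhood of $(u,\tau)=(0,0)$. Let $O$ be an open set contained in both neighbourhoods. For $(u,\tau)\in O$ the function $v(u,\cdot,\tau)$ is $\omega_Y$-psh and lies below $\min(\phi_0,\phi_1)$, so it is at most $\psi_0$. Therefore
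$$\Phi=\psi_0(y)-\log(1+|u|^2)\quad\text{on }O\times Y,$$
and this is nowhere $C^2$ on $O\times\mathcal W$.
\end{proof}

\section{The Case of a Riemann Surface}

We treat two families of envelopes together. In case (G), $X$ is a compact Riemann surface, $\psi_t$ and $U$ are as in \eqref{eq:DR}, and the obstacle is $\min(\phi_0,\phi_1-t)$. In case (H), $\psi_t$ are the Hele-Shaw envelopes on $\PP^1$, the obstacle is $\phi_0:=\phi$, and
$$U(z,s):=\sup_{0\le t\le1}\{\psi_t(z)+ts\}\quad\text{for }s>0.$$
By \cite[Proposition 2.3, Theorem 2.7]{RWDiscs}, in case (H)
\begin{equation}\label{eq:duality}
\Phi(z,\tau)-U(\tau z,-\log|\tau|^2)\text{ is smooth on }\PP^1\times(\D\setminus\{0\}).
\end{equation}
In both cases $\psi_t$ is concave in $t$, and $\Omega_t$ denotes the set where it is less than the obstacle. In case (H) we exclude the pole $z=0$ from all pointwise statements.

\subsection{Variation of the envelopes}

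The next lemma is a version of Hadamard's variational formula; compare \cite{Schaeffer}.

\begin{lemma}\label{lem:expansion}
Suppose $\Omega_T$ is the interior of a compact surface with smooth boundary, which is immersed in $X$ and embedded on its interior. In case (H) assume $0<T<1$, and in case (G) assume $\{\phi_0=\phi_1-T\}\subset\Omega_T$. Then there are harmonic functions $h_1,h_2,\dots$ on $\Omega_T$, with $h_2>0$, such that for each $m$, locally uniformly,
$$\psi_{T+\delta}\le\psi_T-\sum_{i=1}^m\delta^ih_i+O(|\delta|^{m+1}).$$
In case (H), $h_1$ is the Green's function with pole $-\log|z|^2$. Equality holds if the boundary is embedded, and also in case (H) if $\delta<0$. If the boundary is embedded then, outside $\Omega_T$, $\psi_{T+\delta}$ is within $O(\delta^2)$ of its obstacle.
\end{lemma}

\begin{proof}
Enlarge the abstract surface by a collar, and let $d$ be the signed distance to the boundary, positive inside. Near each boundary circle the obstacle is $\phi_j-jt$ for a fixed $j$. The gap $v=\phi_j-jT-\psi_T$ is $C^1$, non-negative, and zero on the boundary. In $\Omega_T$ its Laplacian is a smooth function $\varrho>0$. So $v$ is smooth up to the boundary and $v=\frac12\varrho d^2+O(d^3)$.

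In case (G) let $h_1$ be harmonic with boundary values $j$. Each component of $\Omega_T$ has boundary circles of both types, since otherwise $v$ would be positive and subharmonic on it with zero boundary values. In case (H), $\Omega_T$ is connected. So in both cases the normal derivative $\kappa=\partial h_1/\partial d$ is nowhere zero, by Hopf's lemma.

Given $h_1,\dots,h_m$, smooth up to the boundary, let $P_\delta=\psi_T-\sum\delta^ih_i$, with all terms extended smoothly to the collar. Near the boundary the obstacle at time $T+\delta$ exceeds $P_\delta$ by
$$v+\delta(h_1-j)+\delta^2h_2+\dots+\delta^mh_m.$$
On each normal line this has a non-degenerate minimum at $d=-\delta\kappa/\varrho+O(\delta^2)$. The minimum value $\mu_\delta$ is smooth in $\delta$ and in the boundary point. For $m=1$ it is $-\delta^2\kappa^2/2\varrho+O(\delta^3)$. Adding the term $\delta^mh_m$ changes it by $\delta^mh_m|_{\partial\Omega_T}+O(\delta^{m+1})$. So we can choose the boundary values of the $h_i$ inductively to make $\mu_\delta=O(\delta^{m+1})$. In particular $h_2=\kappa^2/2\varrho>0$ on the boundary.

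Let $\Omega^\delta$ be the domain bounded by the curves of minima. Extend $\mu_\delta$ to be constant on normals, cut it off, and add it to $P_\delta$ to get $\hat P_\delta$. Then $\hat P_\delta$ lies below the obstacle on $\Omega^\delta$, and agrees with it to first order on $\partial\Omega^\delta$. On $\Omega^\delta$ we have $\omega+dd^c\hat P_\delta=O(\delta^{m+1})$, apart from the mass $T+\delta$ at the pole in case (H). Fix a smooth $\vartheta>0$ with $\Delta\vartheta=-1$ on the enlarged surface. For a large constant $c$,
\begin{equation}\label{eq:E}
E_\delta:=\hat P_\delta-\psi_{T+\delta}+c|\delta|^{m+1}\vartheta
\end{equation}
is superharmonic on $\Omega^\delta$ and non-negative on its boundary. So $E_\delta\ge0$, which is the upper bound.

In the remaining cases the closure of $\Omega^\delta$ is embedded in $X$, and we extend $\hat P_\delta$ by the obstacle to a $C^{1,1}$ function. Take its convex combination, with weight a large multiple of $|\delta|^{m+1}$, with a fixed strictly $\omega$-subharmonic candidate. In case (G) we can use $\phi_0-\text{const}$, and in case (H) we can use $t'\log\frac{|z|^2}{1+|z|^2}-\text{const}$ with $T<t'<1$. The result is a candidate for $\psi_{T+\delta}$. This gives the lower bound and the last statement.
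\end{proof}

\subsection{Explicit singularities}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We use the notation of the last proof with $m=2$, and show that the upper bound can be improved for $\delta>0$. Choose a local holomorphic coordinate $x+iy$ centred at a double point of the boundary, so that the two sheets are tangent to $y=0$ and have inner normals $\pm\partial_y$. Let $B_r$ be the disc of radius $r=\epsilon\sqrt\delta$ about the origin, and let $B_r^\pm=B_r\cap\{\pm y\ge0\}$. On $B_r^\pm$ the distance function of the corresponding sheet satisfies $d\ge-O(\epsilon^2\delta)$. So for small $\epsilon$, the set $B_r^\pm$ lies in that sheet of $\Omega^\delta$.

Add a local potential of $\omega$ to $\phi$, $\hat P_\delta$ and $\psi_{T+\delta}$. Then $\phi=\mathfrak h+\frac12\varrho y^2+O(r^3)$ on $B_r$, with $\mathfrak h$ a harmonic polynomial and $\varrho=\Delta\phi(0)$. On either sheet $v=\frac12\varrho y^2+O(r^3)$. Hence
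$$\hat P_\delta=\mathfrak h-\delta\kappa_\pm|y|+O(\epsilon^2\delta r+\delta^2)\quad\text{on }B_r^\pm,$$
with $\kappa_\pm>0$. As $E_\delta\ge0$, the subharmonic function $\psi_{T+\delta}-\mathfrak h$ is at most $-\delta\min(\kappa_+,\kappa_-)|y|+O(\epsilon^2\delta r+\delta^2)$ on all of $\partial B_r$. Fix $\epsilon$ small and let $\delta$ be much smaller. Poisson's formula gives
$$\psi_{T+\delta}-\mathfrak h\le-c_1\delta r\quad\text{on }B_{r/2},$$
with $c_1>0$ independent of $\epsilon$. So for a small fixed $\theta$, on the upper sheet we have $E_\delta\ge\frac12c_1\delta r$ on $B^+_{\theta r}$.

Fix a disc in the upper sheet that is tangent to the boundary at the origin. Its Green's function with pole at $i\theta r/2$ is bounded on the circle of radius $\theta r/4$ about the pole, and is at least a multiple of $r$ on compact subsets. By the minimum principle $E_\delta$ is at least a multiple of $\delta r^2=\epsilon^2\delta^2$ on those subsets. By the minimum principle again, the same holds at each point of $\Omega_T$.

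Thus for each $z\in\Omega_T\setminus\{0\}$ there is a $c>0$ such that, at $z$ and for small $\delta$,
\begin{align*}
\psi_{T+\delta}&=\psi_T-\delta h_1-\delta^2h_2+O(\delta^3)&&\text{if }\delta<0,\\
\psi_{T+\delta}&\le\psi_T-\delta h_1-\delta^2(h_2+c)&&\text{if }\delta>0.
\end{align*}
Take the Legendre transform at $s=h_1(z)$. As $\sigma\to0$, the quantity $U(z,s+\sigma)-U(z,s)-T\sigma$ equals $\sigma^2/4h_2+o(\sigma^2)$ for $\sigma<0$, and lies between $0$ and $\sigma^2/4(h_2+c)$ for $\sigma>0$. So $U$ is not twice differentiable at $(z,h_1(z))$. Since $h_1(f(\tau))=-\log|\tau|^2$, the theorem follows from \eqref{eq:duality}.
\end{proof}

\subsection{Partial regularity}

Where the obstacle is $\phi_j-jt$, the gap $v_t=\phi_j-jt-\psi_t$ solves the obstacle problem
\begin{equation}\label{eq:obstacle}
v_t\ge0,\qquad\Delta v_t=\varrho\,\mathbf 1_{\{v_t>0\}},
\end{equation}
with $\varrho>0$ smooth and independent of $t$. We use two results about \eqref{eq:obstacle}.

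First, each free boundary point is regular or singular. Near a regular point $\{v_t>0\}$ is one side of a smooth curve, and this persists, with uniform bounds on all derivatives, for uniformly close solutions \cite{Caffarelli,KN}.

Second, suppose $v_t$ is an increasing family of solutions on a disc. Suppose that for each $t$, and each compact subset of the boundary circle on which $v_t>0$, there is a $c>0$ with $v_{t+\delta}-v_t\ge c\delta$ on that subset for $\delta>0$. Then the set of $t$ for which there is a singular point has Hausdorff dimension zero. This is due to Franceschini-Zato\'n \cite[Theorem 1.2]{FZ}, following earlier work of Monneau \cite{Monneau}.

\begin{proof}[Proof of Theorem \ref{thm:D}]
By \eqref{eq:duality} it is enough to consider $U$. Call $T$ \emph{regular} if all free boundary points at time $T$ are regular and, in case (G), $\{\phi_0=\phi_1-T\}\subset\Omega_T$. As $\psi_T$ is $C^1$, the last condition holds when $T$ is a regular value of $\phi_1-\phi_0$.

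For $j=0$ the gap $v_t$ is convex in $t$ and vanishes at some earlier time, so locally in $t$ we have $v_{t+\delta}-v_t\ge c\delta v_t$. For $j=1$ the same is true with time reversed. By the second result above and Sard's theorem, almost every $T$ is regular.

By the first result, times near a regular $T$ are regular, and Lemma \ref{lem:expansion} holds for them with equality and with uniform constants. So near $(x,T)$, for $x\in\Omega_T$, the finite differences of $\psi_t$ in $t$ of order $m+1$ and step $\delta$ are $O(\delta^{m+1})$, for every $m$. Since $\psi_t$ is $\omega$-harmonic in $x$, it is smooth in $(x,t)$ there, and $\partial_t^2\psi_t=-2h_2<0$.

Now let $O$ be a non-empty connected open subset of the domain of $U$. The function $\partial_sU$ is continuous, and its value is the maximising $t$. If it is a constant $T$ on $O$, then $U=\psi_T+Ts$ on $O$. The function $\psi_T$ is smooth on $\Omega_T$ and on the interior of each set $\{\psi_T=\phi_j-jT\}$, and the union of these is dense. So $U$ is smooth on some open subset of $O$.

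Otherwise $\partial_sU$ takes a regular value $T$ at some $(x,s)\in O$, and $-s$ is a supergradient of $t\mapsto\psi_t(x)$ at $T$. If $x\notin\Omega_T$, the last statement of Lemma \ref{lem:expansion} gives $s=j$, which is impossible. So $x\in\Omega_T$, and $U$ is smooth near $(x,s)$ by the implicit function theorem.
\end{proof}

\end{document}
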